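\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\def\Z{\mathbb Z}\def\N{\mathbb N}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cV{\mathcal V}\def\cA{\mathcal A}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\mult}{mult}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\begin{document}
\title[Betti numbers of character varieties of classical groups]{Sums over Jordan types and Betti numbers of character varieties of the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Nekrasov--Okounkov formula belongs to a family of sums over partitions which, by work of Schiffmann and Mellit, compute the Betti numbers of $GL_n$-character varieties. We construct sums which do the same in types $B$, $C$ and $D$. They determine the Betti numbers of generic symplectic and special orthogonal character varieties of a once-punctured surface, in every rank and every positive genus. The new factors are quadratic Weyl group multiple Dirichlet series of type $A$, whose weight polynomials we compute by means of a Lefschetz-type bound.
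\end{abstract}
\maketitle

\section{Introduction and notations}

The Macdonald identities of type $\tilde A$ lead to the hook length formula of Nekrasov--Okounkov \cite{NO}:
\begin{equation}\label{NO}
\sum_{\lambda}T^{|\lambda|}\prod_{h\in\mathcal H(\lambda)}\Big(1-\frac z{h^2}\Big)=\prod_{k\ge1}(1-T^k)^{z-1}.
\end{equation}
Its two-parameter deformation \cite{RW,CRV} evaluates the case $g=1$ of a series of Hausel--Rodriguez-Villegas \cite{HRV}, in which $a$ and $l$ are the arm and the leg of a box:
\begin{equation}\label{HRV}
\sum_\lambda T^{|\lambda|}\prod_{\square\in\lambda}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}.
\end{equation}
Building on Schiffmann \cite{Sch}, Mellit \cite{Me1,Me2} proved that \eqref{HRV} and its punctured versions encode the Betti numbers of $GL_n$-character varieties in genus $g$. In these proofs $\lambda$ is the Jordan type of a nilpotent endomorphism of a bundle on a curve over a finite field, and the boxes contribute values of the zeta function of the curve.

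P\'etr\'eolle \cite{MP} and Wahiche \cite{Wa} carried \eqref{NO} and its $q$-analogue to the other classical types. Here we do this for the problem that \eqref{HRV} solves. For general groups, $E$-polynomials of generic character varieties are known \cite{KNWG}, and Jakob--Yun \cite{JY} relate Higgs bundles to indecomposable bundles. We know of no earlier determination of the Betti numbers in arbitrary rank outside type $A$.

Let $G$ be $Sp_n$ ($n$ even) or $SO_n$ ($n\ge3$), and let $g\ge1$. Choose $0<\theta_1<\dots<\theta_{\lfloor n/2\rfloor}<1/2$ in $\frac1s\Z$ such that no sum $\sum_{i\in I}\pm\theta_i$ with $I\ne\varnothing$ is an integer. Let $\mathcal K\subset G(\mathbb C)$ be a conjugacy class with eigenvalues $e^{\pm2\pi \mathrm i\theta_j}$, together with $1$ if $n$ is odd. Set
\[
M=\Big\{(X_1,Y_1,\dots,X_g,Y_g)\in G(\mathbb C)^{2g}\ \Big|\ \prod_i[X_i,Y_i]\in\mathcal K\Big\}\Big/\!\!\Big/G .
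\]

We count points over $\F_q$, where $q\equiv1\pmod4$ and the characteristic is large, and we write $v=q^{1/2}$. Let $C$ be a curve of genus $g$ with function field $F$ and a rational point $p$. We assume that a theta characteristic and all $2$-torsion points of the Jacobian are rational. Put
\[
\zeta(x)=\sum_j\zeta_jx^j=\frac{P(x)}{(1-x)(1-qx)},\qquad \zeta^\circ(x)=(1-x)\zeta(x),
\]
with $\zeta_j=0$ for $j<0$. Objects are always counted with weight $1/|\mathrm{Aut}|$. Over $\F_{q^m}$ our counts are quotients of finite sums $\sum c_i\beta_i^m$, with $c_i\in\Q$ and Weil numbers $\beta_i$. Replacing $\beta^m$ by $v^w$, where $w$ is the weight of $\beta$ and $v$ is now an indeterminate, defines a ring homomorphism $\wt$. For instance $\wt P(x)=(1-vx)^{2g}$. All denominators below have nonzero image under $\wt$.

\begin{thm}\label{main}
Let $\mathbf N^G$ be the sum over symplectic or orthogonal Jordan types of Definition \ref{defN}, and let $\mathbf N^+$ be the type $A$ series defined there. Then
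\[
\sum_j(-v)^j\dim H^j(M,\Q)=c\,v^{\dim M}\,\wt\Big([x^{\nu}]\,\frac{\mathbf N^G}{\mathbf N^+}\Big).
\]
Here $\nu$ is the class of degree $0$ with weights $\pm\theta_i$, together with $0$ if $n$ is odd. The constant $c$ is $1/2$ for $SO_n$ with $n$ even, and $1$ otherwise.
\end{thm}

No unknown count is left on the right-hand side. Propositions \ref{global} and \ref{rules} express each term through $\zeta$ and a family of multiple Dirichlet series $A_r^\eta$. Theorem \ref{lef} gives $\wt A_r^\eta$ as the unique solution of a finite linear system. The resulting formula is recursive: we have not reduced its terms to products over boxes as in \eqref{HRV}. We do not treat exceptional groups, several punctures or the weight filtration of $M$.

The outer frame of the proof, which consists of Jordan types, Eisenstein series and a Harder--Narasimhan factorization, is taken from \cite{Sch,MS,Me2}. The difficulty outside type $A$ is that the Jordan blocks carry quadratic forms, so that the counts are no longer Euler products. In Section \ref{mds} we study the series $A_r^\eta$. In Section \ref{quad} we use them to count quadratic bundles with a flag. Section \ref{jordan} reduces every Jordan type to that count, and the last section proves Theorem \ref{main}.

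\section{Multiple Dirichlet series of type $A$}\label{mds}

Identify the standard basis $\alpha_1,\dots,\alpha_r$ of $\Z^r$ with the simple roots of $A_r$, and let $s_i$ be the simple reflections. For $d\in\Z^r$ write $u^d=\prod u_i^{d_i}$, $|d|=\sum d_i$ and $d_0=d_{r+1}=0$. An \emph{operator} is a map
\[
T(u^e)=\sum_{d\in\N^r}t_d(e)\,u^{e+d}
\]
in which $t_d(e)$ depends only on $e$ modulo $2$. It is thus a matrix of size $2^r$ over series in the $u_i^2$. Its \emph{support} is $\{d\mid t_d\ne0\}$. It has \emph{finite $i$-strings} if the support meets each line $d+\Z\alpha_i$ in a finite set. A bar denotes $v\mapsto v^{-1}$.

Let $\gamma(u;k)=(u-v^{-1})/(1-u/v)$ for even $k$, and $\gamma(u;k)=1$ for odd $k$. For a positive root $\alpha$ set
\[
\gamma_\alpha(u^e)=\gamma\big(u^\alpha;\langle e,\alpha\rangle+|\alpha|+1\big)u^e,\qquad \dot s_i=u_i^{-1}s_i,\qquad\sigma_i=\gamma_{\alpha_i}\dot s_i .
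\]
The $\dot s_i$ generate an action $w\mapsto\dot w$ of the Weyl group. With $\gamma_{-\alpha}=\gamma_\alpha^{-1}=\bar\gamma_\alpha$ we have $\dot w\gamma_\alpha\dot w^{-1}=\gamma_{w\alpha}$.

Chinta--Gunnells \cite{CG} showed that the $\sigma_i$ also generate an action $w\mapsto\sigma_w$. By averaging they constructed an explicit invariant rational function $h_r=\sum_{d\in\N^r}h_d(v)u^d$ with constant term $1$. We need three known properties.
\begin{enumerate}
\item[(H1)] Fix $d_j$ for $j\neq i$ and let $k=d_{i-1}+d_{i+1}$. Then $\sum_{d_i}h_du^{d_i}$ equals $R(u)/(1-u/v)$ for even $k$ and $R(u)$ for odd $k$, where $R$ is a polynomial with $R(u)=u^{2\lfloor k/2\rfloor}R(1/u)$ \cite{CG}.
\item[(H2)] The value of $(1-u_1/v)h_r$ at $u_1=v$ is $h_{r-2}(u_3,\dots,u_r)\prod_{j=2}^r(1-u_2^2\cdots u_j^2)^{-1}$ \cite[Theorem A]{DIPP}.
\item[(H3)] On the space of tuples of monic polynomials $f_i$ of degrees $d_i$, take the intersection complex of the quadratic Kummer sheaf of $\prod\mathrm{Res}(f_i,f_{i+1})$, placed generically in degree $0$. Its Frobenius trace at the origin is $v^{|d|}h_d\in\Z[q]$. See \cite[Theorem 1.1]{Sa} together with \cite[Chapter 2]{Wh} or \cite{SW}. Rescaling the variable shows that $h_d=0$ when $\sum d_id_{i+1}$ is odd.
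\end{enumerate}

Fix a uniformizer at each closed point $x$. For $a\in F^\times$ let $\varepsilon_x(a)=\pm1$ be the quadratic character of the leading coefficient of $a$ at $x$, and put $(a|D)=\prod_x\varepsilon_x(a)^{\mult_xD}$. Quadratic reciprocity reads $(a|\dv b)=(b|\dv a)$. Write $a\sim D$ if $\dv a\equiv D\pmod2$. There are $2^{2g+1}$ such square classes when $D\in2\Pic C$, and none otherwise. The classes $\eta\sim0$ give the characters of $\Pic C/2\Pic C$. Let $\mathcal E$ consist of the $2^{2g}$ classes $\eta\sim 0$ with $\varepsilon_p(\eta)=1$.

\begin{definition}
For $\eta\in\mathcal E$ define an operator by
\begin{equation}\label{defA}
A_r^\eta(u^e)=\sum_{D}\ \operatorname*{avg}_{a_2,a_4,\dots}\ \prod_{i\ \mathrm{odd}}(a_{i-1}a_{i+1}|D_i)\ \prod_{x\ne p}h_{\mult_xD}(v^{\deg x})\ u^{\deg D}.
\end{equation}
Here $D=(D_1,\dots,D_r)$ is effective away from $p$ and has multiplicities $e$ at $p$. For even $i$ we require $D_i\in2\Pic C$ and average over $a_i\sim D_i$. We put $a_0=\eta$, $a_{r+1}=1$ and $A_0^\eta=1$.

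Let $S$ be the operator given by the same summand on the affine line, with $p=0$ and $\eta=1$, where there is no condition on $D$ and $a_i$ is the monic equation of $D_i$.
\end{definition}

In rank one, $\wt A_1^\eta$ is multiplication by $(1-u)^{2g}/(1-vu)$ if $\eta=1$, and by $(1-u)^{2g-2}(1-u/v)$ otherwise.

\begin{lem}\label{fe}
Let $A=A_r^\eta$. The operators $(1-qu_i^2)A$ and $\gamma_{\alpha_i}S$ have finite $i$-strings, we have $S\sigma_i=\bar\sigma_iS$, and
\begin{equation}\label{feA}
A\sigma_i=u_i^{2g-2}s_iA .
\end{equation}
For $r\ge2$, the value of $(1\mp vu_1)A(u^e)$ at $u_1=\pm v^{-1}$ is $0$ if $e_2$ is odd. If $e_2$ is even, it is
\begin{equation}\label{resA}
2^{-2g-1}P(q^{-1})\,v^{-e_1}u_2^{e_2}\prod_{j=2}^r\zeta^\circ(u_2^2\cdots u_j^2/q)\cdot A_{r-2}^\eta(u_3^{e_3}\cdots u_r^{e_r})\big|_{u_3\mapsto\pm u_3}.
\end{equation}
\end{lem}

\begin{proof}
Fix all data of index $j\ne i$. For odd $i$ the sum over $D_i$ is weighted by $(a|D_i)$ with $a=a_{i-1}a_{i+1}$. For $S$ this holds for every $i$, by reciprocity. For $A$ and even $i$, reciprocity turns the sum over $D_i\in2\Pic C$ into a sum over all $D_i$, weighted by $(a|D_i)$ and averaged over $a\sim D_{i-1}+D_{i+1}$; it is zero if no such $a$ exists.

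Put $u=u_i$. In each case this part of the operator sends $\phi(u)$ to a constant times $\phi(\varepsilon_p(a)u)\Lambda(u)$. Here $\Lambda$ is an Euler product over the complement of $\Sigma=\{p\}$ in $C$, respectively of $\Sigma=\{0,\infty\}$ in $\mathbb P^1$. By (H1), it is a palindromic polynomial times $L(u/v,a)$ with the Euler factors at $\Sigma$ removed. Let $k$ be the degree of $D_{i-1}+D_{i+1}$ away from $\Sigma$. Quadratic $L$-functions have root number $1$, so
\[
\Lambda(u)=u^{2g-2+|\Sigma|+k}\Lambda(1/u)\prod_{x\in\Sigma}\varepsilon_x(a)^{\val_xa+1}\,\gamma(\varepsilon_x(a)u;\val_xa)^{-1},
\]
with $g=0$ for $S$. Now $\sigma_i$ sends $\phi(u)$ to $u^{k_0-1}\gamma(u;k_0)\phi(1/u)$, where $k_0=e_{i-1}+e_{i+1}\equiv\val_pa$. Both functional equations follow.

The function $\Lambda$ is a polynomial unless $a$ is a constant square class, in which case it has one simple pole, at $u=\varepsilon_p(a)/v$. For $S$ and $k_0+k$ even, it also vanishes at $u=v$. This gives the assertions on strings.

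For $i=1$ a pole requires $\eta a_2$ to be constant, so that $D_2$ has even multiplicities. The local polynomials then satisfy $R(v^{-1})=v^{-d_2}R(v)$. Multiplying (H2) over all $x\ne p$ gives \eqref{resA}.
\end{proof}

\begin{lem}\label{supp}
Let $T$ have finite $i$-strings for all $i$, and let $c\ge0$. Suppose that $T=u_i^cU_i(\dot s_iT\dot s_i)U_i'$ for each $i$, where $U_i,U_i'$ are supported on $\N\alpha_i$ and have invertible constant terms. Then every $d$ in the support of $T$ satisfies $d\le c\sum_{\alpha>0}\alpha$.
\end{lem}

\begin{proof}
Comparing lowest terms on a line $d+\Z\alpha_i$ shows that $d\mapsto s_id+c\alpha_i$ exchanges the two ends of each $i$-string. These maps therefore preserve the convex hull of the support. So does their composite $d\mapsto w_0d+c\sum_{\alpha>0}\alpha$, and the hull lies in the positive orthant.
\end{proof}

Let $\Gamma=\dot w_0\sigma_{w_0}$. A reduced word for $w_0$ orders the positive roots as $\beta_1,\dots,\beta_m$, and then $\Gamma=\gamma_{\beta_m}^{-1}\cdots\gamma_{\beta_1}^{-1}$. Hence $\Gamma$ is an operator with coefficients in $\Z[v]$. The coefficient of $u^e$ in $\Gamma(u^e)$ is a power $(-v)^{\kappa(e)}$.

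\begin{lem}\label{prod}
We have $S(u^e)=(-v)^{-\kappa(e)}\Gamma(u^e)$.
\end{lem}

\begin{proof}
The Weyl group relations give $\Gamma\sigma_i=\bar\sigma_i\Gamma$, so $\Gamma^{-1}S$ commutes with every $\sigma_i$. Choosing the reduced word with $\beta_m=\alpha_i$ shows, by Lemma \ref{fe}, that $\Gamma^{-1}S$ has finite $i$-strings. By Lemma \ref{supp} with $c=0$, its support is $\{0\}$.
\end{proof}

The main point of the next theorem is the degree bound in (a), which plays the role of the weak Lefschetz theorem. The uniqueness argument is of Kazhdan--Lusztig type.

\begin{thm}\label{lef}
For $r\ge2$, $\wt A_r^\eta$ is the only operator $A$ over $\Q[v^{\pm1}]$ such that:
\begin{enumerate}
\item[(a)] $\prod_{\alpha>0}(u^{2\alpha}-v^{-2})\,A$ has finite support and coefficients in $\Q[v^{-1}]$;
\item[(b)] $A$ satisfies \eqref{feA}, and its residues at $u_1=\pm v^{-1}$ are the images under $\wt$ of those in Lemma \ref{fe};
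\item[(c)] $\bar A=A\bar S$;
\item[(d)] at $v=1$, $A(u^e)$ is the sum of the terms of $u^eh_r^{1-2g}$ whose exponent $d$ has $d_{i-1}+d_{i+1}$ even for $1\le i\le r$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: sheaves.} We may take $e\ge0$. Fix $d\ge e$ satisfying the parity condition in (d); the other monomials do not occur in \eqref{defA}. Let $X$ parametrize tuples $D$ of effective divisors of degrees $d$, together with square roots $N_i$ of $\cO(D_i)$ for even $i$. It is a finite \'etale cover of $\prod\mathrm{Sym}^{d_i}C$. The locus $X^e$ where $\mult_pD=e$ is affine.

On $X^e$ write $D_j=e_jp+D_j^\circ$. For even $i$ let $y_i\in H^0(N_i^2)$ be an equation of $D_i$, with leading coefficient $y_i^*$ at $p$. The product
\[
\prod_{i\ \mathrm{even}}(y_i^*)^{e_{i-1}+e_{i+1}}\,\mathrm{Norm}_{D^\circ_{i-1}+D^\circ_{i+1}}(y_i)
\]
is a section of the square of a line bundle, and it has even degree in each $y_i$. It therefore defines a Kummer sheaf on a dense open subset. Tensor this sheaf with the local system $(\eta|D_1)$, and let $\cA_e$ be the intersection complex on $X^e$, normalized to be perverse, self-dual and of weight $0$.

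\'Etale locally, $X$ is a product of spaces of monic polynomials, one for each point of the support of $D$, and the section is a unit times a product of resultants. By (H3), the trace function of $(-1)^{|d-e|}[\cA_e]$ is the summand of \eqref{defA}. From now on we suppress this sign and the degree $2^{2g\lfloor r/2\rfloor}$ of the cover.

Let $\Delta_e$ and $\nabla_e$ be the $!$- and $*$-extensions of $\cA_e$ to $X$. Both are perverse. By the same local description, the trace of $\nabla_e$ along $X^{e'}$ is that of $\cA_{e'}$ times the trace at the origin of the corresponding $*$-extension for the affine line. Scaling contracts that model to its origin, so this stalk is the global cohomology. It is dual to the compactly supported cohomology, whose trace is a coefficient of $S$. Trace functions determine classes in the Grothendieck group, so
\begin{equation}\label{nabla}
[\nabla_e]=\sum_{e'}\big([u^{e'}]\,\bar S(u^e)\big)\,[\Delta_{e'}],
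\end{equation}
where $v$ stands for a half Tate twist. Taking cohomology and using Poincar\'e duality on $X^e$ gives (c).

\emph{Step 2: the bound.} By Lemma \ref{prod}, the coefficients in \eqref{nabla} have degree at most $\kappa(e)$ in $v$. Each $\Delta_{e'}$ has weights $\le0$. Since $\nabla_e$ is perverse, its constituents do not cancel in the Grothendieck group, so $\nabla_e$ has weights $\le\kappa(e)$. As $X$ is projective, $H^j(X,\nabla_e)$ has weights $\le j+\kappa(e)$ \cite{BBD}. This group is $H^j(X^e,\cA_e)$, and it vanishes for $j>0$ by Artin's theorem.

Thus $A\bar S(u^e)$ has degree at most $\kappa(e)$, which means that $A\bar\Gamma$ has coefficients in $\Q[v^{-1}]$. Now $\bar\Gamma^{-1}$ is a product of the $\gamma_\alpha^{-1}$, and each $(u^{2\alpha}-v^{-2})\gamma_\alpha^{-1}$ has coefficients in $\Z[v^{-1}]$. This proves the degree bound in (a). The support is finite by Lemma \ref{fe} and Lemma \ref{supp} with $c=2g+1$. Property (b) is Lemma \ref{fe}.

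\emph{Step 3: Euler characteristics.} At $v=1$ the coefficients of $A$ are Euler characteristics. Stratify $X^e$ by the pattern of multiplicities. On a stratum where the product of the $h$'s is nonzero, the sign in \eqref{defA} is the trace of a rank one sheaf of order at most $2$, by the last assertion of (H3). Tensoring with such a sheaf preserves Euler characteristics, and the cover $X$ multiplies them by its degree \cite{Il}. We may therefore replace \eqref{defA} by $u^e\prod_{x\neq p}h_r(u^{\deg x};v^{\deg x})$. Write $h_r$ as a formal product of factors $(1-v^ju^d)^{\pm1}$. Since $\wt\zeta^\circ(x)=(1-x)^{2g-1}$ at $v=1$, we obtain (d).

\emph{Step 4: uniqueness.} Let $\delta$ be the difference of two solutions. By (a) it is rational, with at most simple poles along the divisors $qu^{2\alpha}=1$, $\alpha>0$. By (b) there is no pole for $\alpha_1$. For $\alpha\ne\alpha_i$, equation \eqref{feA} shows that there is a pole for $\alpha$ if and only if there is one for $s_i\alpha$. So $\delta$ is polynomial, and by (a) its coefficients lie in $\Q[v^{-1}]$.

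In the affine line model, let $\ell_e$ be the generating series of the weight polynomials of the stalks at the origin of the intermediate extensions of $\cA_e$. Then $\ell_e\in u^e(1+v^{-1}\Z[v^{-1}][[u]])$, with lowest term $u^e$. Contraction and self-duality give $S\ell_e=\bar\ell_e$. By (c), $\delta(\ell_e)$ is invariant under the bar. Its coefficients lie in $\Q[v^{-1}]$, so they are constant, and they vanish by (d). The $\ell_e$ are unitriangular in the monomials, hence $\delta=0$.
\end{proof}

Lemma \ref{supp} bounds the support in (a), and (c) then bounds the powers of $v$. So (a)--(d) is a finite linear system over $\Q$.

\begin{ex}
Let $g=1$ and $r=2$. Put $u_i^2=y_i/y_{i-1}$ and $\xi(x)=(1-vx)^2/((1-x)(1-v^2x))$, which is the weight of a box in the genus one case of \eqref{HRV}, up to a change of variables. The argument of Step 4 gives
\[
\wt A_2^\eta(h_2)=\frac14\Big(1+\sum_{i=0}^2\prod_{j\ne i}\xi(y_j/y_i)\Big).
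\]
The sum accounts for the residues, and the constant is fixed by the Euler characteristic.
\end{ex}

\section{Quadratic bundles with a flag}\label{quad}

A conjecture of Jacquet predicts that orthogonal periods are products of two metaplectic Whittaker coefficients. Chinta--Offen \cite{CO} studied this for Eisenstein series on $GL_3$. We prove the version that we need, starting with a local statement.

Let $\cO=\F_q[[\pi]]$ and let $\varepsilon$ be the character of the leading coefficient. Given nonzero $a_1,\dots,a_f\in\cO$ and $a_0=1$, take the quadratic space with orthogonal basis $e_i$ of norms $a_i/a_{i-1}$. Let $n(a)$ be the number of chains $E_1\subset\dots\subset E_f$ such that $E_i$ is a lattice in $\langle e_1,\dots,e_i\rangle$ with determinant $\cO\,e_1\wedge\dots\wedge e_i$, and the form is integral on $E_f$.

For $d,d'\in\Z^f$ with $d'_f=0$, put $d_i^+=d_i'$ if $f-i$ is odd and $d_i^+=d_i-d'_i$ if $f-i$ is even. Put $d^-=d-d^+$, regarded as an element of $\Z^{f-1}$.

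\begin{proposition}\label{local}
With $d=\val a$ we have
\[
n(a)=v^{|d|}\sum_{0\le d'\le d,\ d'_f=0}h_{d^+}h_{d^-}\prod_{i<f}\varepsilon(a_{i-1}a_{i+1})^{d'_i}.
\]
\end{proposition}

\begin{proof}
Splitting off unimodular summands gives $n(a)=1$ for $d=0$ or $d=\alpha_f$, and $n(a)=1+\varepsilon(a_{i-1}a_{i+1})$ for $d=\alpha_i$ with $i<f$. So the formula holds for $|d|\le1$. We extend it by means of a small map.

\emph{A bound.} We claim that $n(a)=O(q^{(|d|-2)/2})$ as $q\to\infty$ when $|d|\ge2$. Let $\cV$ be the vector space of chains of linear maps between spaces of dimensions $1,\dots,f$, with a symmetric form on the last one. Let $a_i$ be the discriminant of the form induced on the $i$-th space. The group $L=\prod SL_i$ acts simply transitively on the fibres of $a$ over $\mathbb G_m^f$. The volume forms of $\cV$ and of $L\times\mathbb A^f$ transform by the same character of $\prod GL_i$, so they are proportional. Hence the image of Haar measure on $\cV(\cO)$ is $\mathrm{vol}(L(\cO))\,n(a)\,da$.

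Count pairs of distinct chains by their relative position $\xi$, a dominant coweight of $L$, as in the monopole formula \cite{BFN}. This gives
\[
\int n(a)(n(a)-1)\,da=(1+O(q^{-1}))\sum_{\xi\ne0}q^{-\Delta(\xi)},\qquad2\Delta(\xi)=\sum_{\chi}|\langle \chi,\xi\rangle|-\sum_{\alpha}|\langle\alpha,\xi\rangle|,
\]
where $\chi$ runs over the weights of $\cV$ and $\alpha$ over the roots of $L$. For $t\ge1$, let $b_i$ and $c_i$ be the numbers of entries $\ge t$ and $\le-t$ in the $i$-th component of $\xi$. On expanding the absolute values level by level, the linear terms cancel. We find that $2\Delta$ is the sum, over $t\geq 1$, of the squares of the successive differences in the sequence
\[
0,\ b_1,\dots,b_f,\ c_f,\dots,c_1,\ 0 .
\]
Thus $\Delta$ is a positive integer which grows at least linearly in $\xi$. It equals $1$ only if there is a single level and the sequence is the indicator of an interval. The interval is symmetric and avoids $b_1$, because $\xi$ has trace zero. There are $f-1$ such $\xi$, so the integral is $(f-1)q^{-1}+O(q^{-2})$. The terms with $|d|=1$ already contribute this much. Each class of $a$ modulo squares of units has measure of order $q^{-|d|}$, and the claim follows.

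\emph{The small map.} Fix constants $c_i\in\F_q^\times$. Let $Y$ parametrize chains of bundles of ranks $1,\dots,f$ on the affine line, with trivialized determinants and a form on the last one, such that $a_i/c_i$ is monic of degree $d_i$.

The map $Y\to\mathbb A^{|d|}$ is projective. Indeed, by Cramer's rule $E_i$ lies between the module spanned by the $a_{j-1}e_j$, $j\le i$, and its dual. This makes $Y$ a closed subscheme of a product of relative Quot schemes. The scheme $Y$ is smooth, since all data lift along square-zero extensions and monicity is restored by rescaling the trivializations. Its tangent space is the cokernel of the infinitesimal action $\bigoplus\mathrm{End}\,E_i\to\cV$. This map has determinant a constant times $a_1\cdots a_f$, so $Y$ has pure dimension $|d|$.

The fibres are products of local fibres. By the claim, a point with multiplicities $d_x$, $|d_x|\ge2$, contributes at most $(|d_x|-2)/2$ to the dimension of the fibre, while it contributes $|d_x|-1$ to the codimension of the stratum. So the map is small, and the direct image of the constant sheaf is an intersection complex.

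Now factor each monic polynomial into two monic factors, of degrees $d'_i$ and $d_i-d_i'$, in all possible ways. This defines a finite map to $\mathbb A^{|d|}$. Push forward the exterior product of the complexes of (H3) for $d^+$ and $d^-$, twisted by the constant sign $\prod\varepsilon(c_{i-1}c_{i+1})^{d_i'}$. The result is again an intersection complex. The two have the same traces where $a_1\cdots a_f$ is squarefree, by the case $|d|\le1$: the symbols between two primed factors occur twice and cancel. Both have finite monodromy there, so they are isomorphic. Comparing traces at the origin proves the formula.
\end{proof}

At the puncture we need other lattices. For $\lambda\in\mathbb R^f$ let $\cV_\lambda$ be the set of symmetric matrices $Q$ with $\val Q_{ij}\ge\lambda_i+\lambda_j$. Let $\rho_\lambda(a)$ be the probability density of the leading minors $a=(a_1,\dots,a_f)$ of a uniform element of $\cV_\lambda$. It is invariant under squares of units, and under $a_i\mapsto c^ia_i$ for a unit $c$. Hence it has an expansion
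\[
\rho_\lambda(a)=\sum_{d'\in\{0,1\}^{f-1}}\rho_\lambda(d,d')\prod_{i<f}\varepsilon(a_{i-1}a_{i+1})^{d_i'},\qquad d=\val a .
\]
We compute it with a rank one functional equation of the kind used by Hironaka \cite{Hi}. Fix $i<f$ and the $a_j$ with $j\neq i$. Put $k=\val(a_{i-1}a_{i+1})$ and $\epsilon=\varepsilon(a_{i-1}a_{i+1})$. For a unit $c$ write
\[
R_\lambda(u)=\frac1{1-u^2/q}\sum_j\rho_\lambda|_{a_i=c\pi^j}\,(u/v)^j=R^+(u)+\varepsilon(c)R^-(u).
\]
Let $(p^+,p^-)$ be $((1-u/v)(1-\epsilon u/v),\,1)$ for even $k$, and $(1-u/v,\,1-\epsilon u/v)$ for odd $k$. Let $\iota$ replace $R^\pm(u)$ by $u^{k-2+\deg p^\pm}p^\pm(1/u)R^\pm(1/u)/p^\pm(u)$.

\begin{lem}\label{punct}
The following rules determine every $\rho_\lambda(d,d')$ as a rational function of $v$.
\begin{enumerate}
\item Adding $1$ to $\lambda_i$ multiplies $a_i,\dots,a_f$ by $\pi^2$. Adding $1/2$ to all the $\lambda_i$ multiplies each $a_j$ by $\pi^j$.
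\item If $0\le\lambda_{i+1}-\lambda_i\le1$ and $\lambda'$ is obtained by exchanging these two entries, then
\[
(1-u^2)R_{\lambda'}=(1-qu^2)\,\iota R_\lambda+(q-1)u^2R_\lambda .
\]
\item Suppose that exactly one of the sums $\lambda_i+\lambda_j$, $i\le j$, is an integer, and condition on $\val Q_{ij}=\lambda_i+\lambda_j$. If $(i,j)=(1,1)$, then $a_1$ is uniform in $\pi^{2\lambda_1}\cO^\times$. If $(i,j)=(1,2)$, then $a_1$ is uniform in $\pi^{\lceil2\lambda_1\rceil}\cO$ and $a_2$ is a square of valuation $2(\lambda_1+\lambda_2)$. In both cases $(a_{j+1}/a_j,\dots,a_f/a_j)$ is independent of these, with density $\rho_{(\lambda_{j+1},\dots,\lambda_f)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Rule (1) is clear. In (3), the Schur complement of the leading block is uniform in the smaller lattice.

For (2), first take a binary form $\langle b,b'\rangle$ with $b$ a unit and $\val b'=\delta\ge0$. Put $\epsilon=\varepsilon(bb')$. The density of its values on $\cO^2$ at $c\pi^j$ is as follows.
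\begin{itemize}
\item For $0\le j<\delta$ it is $q^{j/2}(1+\varepsilon(bc))$ if $j$ is even, and $0$ if $j$ is odd.
\item For $j\ge\delta$ and odd $\delta$ it is $q^{(\delta-1)/2}(1+\epsilon^j\varepsilon(bc))$.
\item For $j\ge\delta$ and even $\delta$ it is $q^{\delta/2}(1-\epsilon/q)(1+\epsilon+\dots+\epsilon^{j-\delta})$.
\end{itemize}
Summing against $(u/v)^j$ gives a series fixed by $\iota$, with $k=\delta$. By scaling, the same holds for any binary form whose discriminant has valuation $k$.

Apply this to $a_{i-1}$ times the Schur complement of $Q$ on the plane $\langle e_i,e_{i+1}\rangle$, with the two lattices $\cO^2$ and $\pi\cO\oplus\cO$. The set $\cV_\lambda$ is stable under $e_i\mapsto e_i+\cO e_{i+1}$ and $e_{i+1}\mapsto e_{i+1}+\pi\cO e_i$. So after averaging over $Q$, the two series are proportional to $qR_\lambda+R_{\lambda'}$ and $u^2R_\lambda+R_{\lambda'}$. They are fixed by $\iota$ and $u^2\iota$ respectively. Eliminating $\iota R_{\lambda'}$ gives (2).

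To determine $\rho_\lambda$, decrease $\lambda$ slightly to make it generic, and then move it to $\lambda+(\frac12,\dots,\frac12)$. We cross $f(f+1)/2$ walls, one at a time. At each wall, the density before is $q^{-1}$ times the density after, plus $1-q^{-1}$ times a conditional density. Rules (1) and (2) are linear and move the wall to position $(1,1)$ or $(1,2)$. So the conditional density is known by (3) and induction on $f$. By (1) we thus know the difference between $\rho_\lambda$ and a multiple of a shift of $\rho_\lambda$ towards higher valuations. This determines $\rho_\lambda$.
\end{proof}

Let $\cC$ be the orbifold curve obtained from $C$ by taking an $s$-th root of $p$. Bundles on $\cC$ are parabolic bundles on $C$. Its canonical bundle $\omega$ has degree $2g-1-1/s$. The \emph{class} of a bundle records its degree and its weights at $p$. It is a sum of classes $[d]$ of line bundles of degrees $d\in\frac1s\Z$, and Euler characteristics are computed from $\chi([d])=\lfloor d\rfloor+1-g$.

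Consider bundles $E$ on $\cC$ with a complete flag of subbundles, whose graded pieces have degrees $e=(e_1,\dots,e_f)$, and with a symmetric form which is generically nondegenerate on each step. Let $Y^{Sp}(e)$ count them when the form takes values in $\omega$. Let $Y^{SO}(e)$ count them when the form takes values in $\cO_\cC$ and $E$ is \emph{oriented}, that is, $\det E$ is given a section of norm $1$. Thus $Y^{SO}(e)=0$ unless $|e|=0$, and $Y^{Sp}(\varnothing)=1$, $Y^{SO}(\varnothing)=2$, $Y^{SO}(0)=1$.

\begin{proposition}\label{global}
Put $(t,g')=(1-1/s,\,g-1)$ for $Sp$ and $(t,g')=(0,0)$ for $SO$. Set
\[
\lambda_i=e_i-\lfloor e_i\rfloor-\frac t2,\qquad\delta_i=2\sum_{j\le i}(g'-\lfloor e_j\rfloor),\qquad c=\sum_{i<j}\lceil\lambda_j-\lambda_i\rceil-\sum_{i\le j}\lceil\lambda_i+\lambda_j\rceil .
\]
For $f\ge1$, $Y^{Sp}(e)$ is the coefficient of $u^\delta$ in
\[
\frac{2^{2g(f-1)}q^{c}\,v^{|\delta|}}{\prod_{1\le i\le j<f}\zeta^\circ(u_i^2\cdots u_j^2/q)}\sum_{\eta\in\mathcal E}\sum_{d,d'}v^{-|d|}\rho_\lambda(d,d')\,A_f^\eta(u^{d^+})\,A_{f-1}^\eta(u^{d^-}).
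\]
For $f\ge2$ and $|e|=0$, $Y^{SO}(e)$ is given by the same formula with $A_f^\eta(u^{d^+})$ replaced by $2^{-2g}u_f^{d_f}A_{f-1}^\eta(u^{d^+}u_f^{-d_f})$.
\end{proposition}

\begin{proof}
In the symplectic case, twist $E$ by the inverse of the theta characteristic. In both cases the $i$-th minor is then a section of the square of a line bundle on $C$, with a divisor $D_i$ of degree $\delta_i$. It defines a class $a_i\sim D_i$. Given these data, the bundle is specified by choosing a lattice at each point. Hence $Y^{Sp}=2^{2gf}\sum_D\operatorname{avg}_a\prod_xn_x$, where $D_i\in2\Pic C$ and $n_x$ is the number of local choices.

At $p$ the lattices with given graded pieces form one orbit of the unitriangular group. Gaussian elimination identifies $dQ$ with $da$ times the Haar measure of that group, so $n_p=q^c\rho_\lambda$. At the other points, Proposition \ref{local} counts chains which need not be saturated. By Hermite normal form, the chains with a given saturation have generating function $\prod_{i\le j<f}(1-q^{j-i}y_i\cdots y_j)^{-1}$, where $y_i=u_i^2/q$ marks the colength of $E_i$. This accounts for the denominator.

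Expanding the local factors gives a sum over decompositions $D=D'+D''$, with the sign $\prod_i(a_i|D'_{i-1}+D'_{i+1})$. Regroup them into tuples $D^+$ and $D^-$ as above. Call a tuple \emph{balanced} if the two neighbours of each index have sum in $2\Pic C$. Only balanced tuples contribute to \eqref{defA}. The average over $a$ is nonzero exactly when $D'$ is balanced. Together with the conditions $D_i\in2\Pic C$, this says that $D^+$ and $D^-$ are balanced and $D_1\in2\Pic C$. Since $\delta_1$ is even, the last condition is imposed by $2^{-2g}\sum_\eta(\eta|D_1)$.

For even $i$ write $a_i=a_i'a_i''$ with $a'_i\sim D_i'$ and $a''_i\sim D''_i$. Applying reciprocity to the factors with odd $i$ turns the sign into
\[
\prod_{i\ \mathrm{odd}}(a''_{i-1}a''_{i+1}|D'_i)\,(a'_{i-1}a'_{i+1}|D''_i).
\]
Together with $(\eta|D_1)$, this is the product of the signs of $D^+$ and $D^-$ in \eqref{defA}. In the oriented case $a_f=1$ and $D_f=\delta_fp$ are fixed, and the same argument applies to the indices $i<f$.
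\end{proof}

\section{Combinatorics of Jordan types}\label{jordan}

A \emph{nilpotent object} is a symplectic, respectively oriented orthogonal, bundle $V$ on $\cC$ with a skew-adjoint nilpotent map $\varphi:V\to V\otimes\omega$. It is \emph{flagged} if $K=\ker\varphi$ has a complete flag of subbundles $K_1\subset\dots\subset K_r=K$. Put $d_i=\deg K_i/K_{i-1}$. The powers of $\varphi$ embed the quotients $\ker\varphi^{j+1}/\ker\varphi^j$ in $K\otimes\omega^j$. Hence the objects of a given class $\nu$ for which the slopes of $K$ are bounded above form a bounded family. In particular, all sums in this section are finite.

Over $F$, the space $K$ is filtered by the $K\cap\operatorname{im}\varphi^{j-1}$. The graded pieces carry nondegenerate forms, which are alternately symmetric and alternating. The centralizer of $\varphi$ induces every automorphism of $K$ preserving this structure. By Gaussian elimination, we can therefore write $V_F=V_1\oplus\dots\oplus V_r$, where $V_i$ is a Jordan block of some size $\mu_i$ with socle $Fe_i$, the flag is spanned by $e_1,e_2,\dots$, and $V_i$ pairs only with $V_{\tau(i)}$ for an involution $\tau$.

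\begin{definition}
The \emph{Jordan type} of the flagged object is $O=(\mu,\tau)$. We have $\mu_{\tau(i)}=\mu_i$. At a fixed point of $\tau$, $\mu_i$ is even for $Sp$ and odd for $SO$. Let $Z_O(\nu;d)$ count the flagged objects of type $O$, class $\nu$ and degrees $d$.

Let $s_iO$ be obtained by exchanging the indices $i$ and $i+1$. We call $i$ an \emph{ascent} if $s_iO\ne O$ and $(\mu_i,\tau(i))<(\mu_{i+1},\tau(i+1))$ lexicographically.
\end{definition}

The type is an invariant, because it can be read from dimensions of intersections and ranks of pairings. Define $m_j$ for $j\in\frac1s\N$ by $\sum m_jx^j=(\sum_{j\in\frac1s\N}\zeta_{\lfloor j\rfloor}x^j)^{-1}$, and put $J=P(1)/(q-1)$.

\begin{proposition}\label{rules}
The following rules determine all $Z_O(\nu;d)$.

\emph{(1)} If $i$ is an ascent, then
\[
Z_O(\nu;d)=\sum_{a+b=d_i+d_{i+1}}\ \sum_{j}m_j\,\zeta_{\lfloor b-d_i-j\rfloor}\,q^{\lfloor a-d_i-j\rfloor+1-g}\,Z_{s_iO}(\nu;d_1,\dots,a,b,\dots,d_r),
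\]
where $a$ and $b$ are in positions $i$ and $i+1$.

\emph{(2)} Suppose $\mu_1\ge3$, or $\mu_1=2$ and $\tau(1)\ne1$. Form $O'$ by subtracting $1$ from $\mu_1$, subtracting $1$ from $\mu_{\tau(1)}$, and moving the first index to the end. Then
\[
Z_O(\nu;d)=\sum_b\zeta_{\lfloor d_1+\deg\omega-b\rfloor}\,q^{\chi(\mathfrak m\otimes\omega)-\chi(\mathfrak n)}\,Z_{O'}(\nu';d_2,\dots,d_r,b).
\]
Here $\nu'=\nu-[d_1]-[-d_1]$, $\mathfrak n=\Hom(V',\ell)\oplus\mathfrak z$ and $\mathfrak m=\Hom(V'/K',\ell)\oplus\mathfrak z$. The bundles $\ell$, $V'$, $K'$ have classes $[d_1]$, $\nu'$, $[d_2]+\dots+[d_r]+[b]$, and $\mathfrak z$ is $\ell^2$ for $Sp$ and $0$ for $SO$.

\emph{(3)} For $Sp$, let $\mu=(2^f,1^{2b})$, with $\tau$ fixing the first $f$ indices and reversing the others. Then
\[
Z_O=J^bq^{-\chi(\mathfrak n)}Y^{Sp}(-d_f,\dots,-d_1),\qquad\mathfrak n=\sum_{i\le j\le f+b}[d_i+d_j]+\sum_{i<j,\ f<j\le f+b}[d_i-d_j].
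\]
For $SO$, let $\mu=(1^{f+2b})$, with $\tau$ fixing the middle $f$ indices and reversing the others. Then
\[
Z_O=J^bq^{-\chi(\mathfrak n)}Y^{SO}(d_{b+1},\dots,d_{b+f}),\qquad\mathfrak n=\sum_{i\le b}\ \sum_{i<j\le r-i}[d_i-d_j].
\]
These formulas hold if $d_{\tau(i)}=-d_i$ whenever $\tau(i)\ne i$, and $\nu$ equals $\sum_{i\le f+b}([d_i]+[-d_i])$, respectively $\sum_i[d_i]$. Otherwise $Z_O=0$.
\end{proposition}

\begin{proof}
(1) Forget $K_i$, and let $\ell\subset\Pi=K_{i+1}/K_{i-1}$ be the line spanned by $e_{i+1}$. Inserting $\ell$ gives a flag of type $s_iO$. Let $U$ be the group of automorphisms of $(V_F,\varphi)$ which preserve this flag and act trivially on its graded pieces. It is unipotent, and it is split by the Cayley transform.

Let $\psi$ embed $V_i$ in $V_{i+1}$ as an $F[\varphi]$-module and kill the other blocks. Its adjoint $\psi^*$ kills $K$ if $\mu_i<\mu_{i+1}$. Otherwise it sends $e_{\tau(i+1)}$ to a multiple of the earlier vector $e_{\tau(i)}$, and acts trivially on $\Pi$. So $\psi-\psi^*\in\operatorname{Lie}U$, and $U$ maps onto $\Hom(\Pi/\ell,\ell)$. It follows that the lines giving type $O$ are exactly those different from $\ell$.

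The adelic points of $U$ act on the lattices in $V_F$. They preserve the class $\nu$ and the degrees of the flag through $\ell$. Integrating over the compact quotient of this adelic group by $U(F)$ shows that the extension class of $\Pi$ in $\mathrm{Ext}^1(\Pi/\ell,\ell)$ is uniformly distributed. Let $a=\deg\ell$ and $b=\deg\Pi/\ell$. There are $\zeta_{\lfloor b-y\rfloor}$ subsheaves of $\Pi/\ell$ of degree $y$, and each has on average $q^{\lfloor a-y\rfloor+1-g}$ lifts to $\Pi$. Inversion with the $m_j$ passes from subsheaves to subbundles.

(2) The line $\ell=K_1$ lies generically in $\operatorname{im}\varphi$, so $K\subset\ell^\perp$. Let $\varphi'$ be the map induced on $V'=\ell^\perp/\ell$, and let $K'$ be its kernel. The normal form shows that $K'$ has rank $r$. It also shows that the flag $K_2/\ell\subset\dots\subset K/\ell\subset K'$ has type $O'$, and that $\varphi$ induces a nonzero map $\beta$ from its last graded piece to $\ell\otimes\omega$. Given $V'$ and its flag, the pairs $(\ell,\beta)$ correspond to effective divisors. This gives the factor $\zeta$.

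Let $U$ now be the unipotent radical of the stabilizer of $\ell$, whose Lie algebra is $\mathfrak n$. The maps $\varphi$ over $F$ inducing $\varphi'$ and $\beta$ form an affine space under $(\mathfrak m\otimes\omega)_F$. The group $U$ acts transitively on it. Indeed, $y\in\Hom(V',\ell)$ changes the first component by $y\varphi'$, and the $y$ with $y\varphi'=0$ move the component in $\mathfrak z$ arbitrarily, because $\beta\ne0$. So all these $\varphi$ have type $O$. The stabilizer is split unipotent and has Tamagawa number $1$. Unfolding the adelic count gives the volume of the integral points of the affine space divided by that of $U$, which is $q^{\chi(\mathfrak m\otimes\omega)-\chi(\mathfrak n)}$.

(3) For $Sp$ we have $K=K_f^\perp$, and $\varphi$ is a symmetric form on $K_f^*$. The isotropic flag $K_f\subset\dots\subset K_{f+b}$ reduces $V$ to a parabolic subgroup with nilradical $\mathfrak n$, and all the remaining data depend only on the Levi bundle. The bundles above a given Levi bundle have total weight $q^{-\chi(\mathfrak n)}$. For $SO$ we have $\varphi=0$, and we use $K_1\subset\dots\subset K_b$ in the same way.

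Finally, rule (1) lowers the number of pairs $i<j$ with $(\mu_i,\tau(i))<(\mu_j,\tau(j))$, and rule (2) lowers the rank. If there is no ascent, then $\mu$ is a partition. On each interval of equal parts, either all indices are fixed or the two ends are exchanged, and the same holds inductively inside. If in addition (2) does not apply, the type is therefore one of those in (3).
\end{proof}

For bundles without a form, let $Z^{GL}(\nu;d)$ count the flagged objects of all Jordan types together. The proof of (2) applies with $V'=V/\ell$, $\nu'=\nu-[d_1]$ and $\mathfrak z=0$, except that $\beta$ may now vanish. This gives
\begin{equation}\label{gl}
Z^{GL}(\nu;d)=\sum_b\zeta_{\lfloor d_1+\deg\omega-b\rfloor}\,q^{\ast}Z^{GL}(\nu';d_2,\dots,d_r,b)+J\,q^{\ast}Z^{GL}(\nu';d_2,\dots,d_r).
\end{equation}
In each term the exponent $\ast$ is $\chi(\mathfrak m\otimes\omega)-\chi(\mathfrak n)$, computed with the class of $K'$ given by the displayed degrees. The initial values are $Z^{GL}(0;\varnothing)=1$, and $0$ in all other cases where the rank or $r$ is zero.

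\section{Proof of Theorem \ref{main}}

It remains to forget the flag and to impose stability. Put $N_j=4gnj-gj^2$. A bundle on $C$ is \emph{admissible} if each of its subbundles of rank $j$ has degree at most $N_j$. A nilpotent object is admissible if the direct image of $K$ on $C$ is. The flag of this direct image has degrees $\lfloor d_i\rfloor$.

For $d\in\Z^r$ define the following Laurent series in the ratios $w_{i+1}/w_i$, where $\mathbf 1$ denotes an indicator:
\begin{multline*}
\Phi_w(d)=\sum_{\sigma\in\mathfrak S_r}\ \prod_{\substack{i<j\\\sigma(i)>\sigma(j)}}\frac{q^{1-g}\zeta(w_{\sigma(i)}/w_{\sigma(j)})}{\zeta(q^{-1}w_{\sigma(i)}/w_{\sigma(j)})}\ \prod_i(q^{-i}w_{\sigma(i)})^{d_i}\\
\times\prod_{j<r}\big(\mathbf 1_{d_1+\dots+d_j\le N_j}-\mathbf 1_{\sigma(j)>\sigma(j+1)}\big).
\end{multline*}
For a function $Z$ of $d\in(\frac1s\Z)^r$, $r\ge0$, put
\[
\langle Z\rangle=\sum_r\ \sum_{e\le N_r}\ \Big(\sum_{d\,:\,\sum\lfloor d_i\rfloor=e}Z(d)\,\Phi_w(\lfloor d\rfloor)\Big)\Big|_{w_i=q^i}.
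\]

\begin{lem}\label{trunc}
Let $Z$ be $\sum_OZ_O(\nu;\cdot)$ or $Z^{GL}(\nu;\cdot)$. Each inner sum above is a Laurent polynomial divided by $\prod_{i<j}(1-qw_j/w_i)P(q^{-1}w_j/w_i)$, and almost all of them vanish. The number of admissible objects of class $\nu$ is $\langle Z\rangle$.
\end{lem}

\begin{proof}
This is the truncation of Langlands and Arthur \cite{Ar}. For a bundle $B$ of rank $r$ on $C$, let $E(B)=\sum\prod_i(q^{-i}w_i)^{d_i}$, summed over the complete flags of $B$. We use two standard facts on this Eisenstein series \cite{Har,MW}. First, it is rational with the stated denominator, and the exponents in its numerator are bounded on bounded families, independently of $q$. Second, for a partial flag $\mathcal F$, let $E_{\mathcal F}$ be the average of $E$ over all extensions with the same graded pieces. Then $E_{\mathcal F}$ is given by the first line of $\Phi_w(d)$, with $\sigma$ increasing on the blocks of $\mathcal F$, summed over the complete flags refining $\mathcal F$.

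We have $E(B)=1$ at $w_i=q^i$. Indeed, by induction, setting $w_i=q^i$ for $i\ge2$ leaves $\sum x^{-\deg\ell}$ over the line subbundles, with $x=q/w_1$. This is the corresponding sum over line subsheaves divided by $\zeta(x)$, and by Riemann--Roch the two have the same residue at $x=1$.

Let $\deg B\le N_r$. Define the \emph{excess} of a proper subbundle of rank $j$ as its degree minus $N_j$, and give $B$ excess $0$. The second fact gives
\begin{equation}\label{alt}
\sum_{\text{complete flags}}\Phi_w(d)=\sum_{\mathcal F}(-1)^{|\mathcal F|}E_{\mathcal F},
\end{equation}
where $\mathcal F$ runs over the chains of subbundles of positive excess, including the empty chain. It suffices to show that \eqref{alt} is $E(B)$ if $B$ is admissible and $0$ otherwise.

Since $N_j$ is concave, the excess is supermodular. So each $\mathcal F$ has a unique Harder--Narasimhan refinement $\mathcal G$ with respect to the excess. At an added step of rank $j$, the ordinary slopes on the two sides differ by at least $2N_j-N_{j-1}-N_{j+1}=2g$. The corresponding extensions split, and thus $E_{\mathcal F}=E_{\mathcal G}$.

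For fixed $\mathcal G$, the total coefficient of $E_{\mathcal G}$ is a product over its steps. The factor at a step is the indicator that the excess polygon is strictly concave there, minus the indicator that the excess is positive. If some step has positive excess, the factor at the first maximum vanishes. Otherwise the factor at a minimum vanishes. So only the empty $\mathcal G$ contributes, and it occurs exactly when $B$ is admissible.
\end{proof}

\begin{definition}\label{defN}
Let $\mathfrak g_\nu$ be the class of the adjoint bundle of an object of class $\nu$. Working in ranks at most $n$, set
\[
\mathbf N^G=\sum_\nu q^{\chi(\mathfrak g_\nu)}\Big\langle\sum_OZ_O(\nu;\cdot)\Big\rangle x^\nu,\qquad\mathbf N^{GL}=\sum_\beta q^{\chi(\beta\otimes\beta^*)}\big\langle Z^{GL}(\beta;\cdot)\big\rangle y^\beta,
\]
where the terms are given by Proposition \ref{rules} and \eqref{gl}. To obtain $\mathbf N^+$, keep the terms of $\log\mathbf N^{GL}$ with $\deg\beta>0$, exponentiate, and substitute $y^\beta=x^{\beta+\beta^*}$.
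\end{definition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V_+$ be the part of positive slope in the Harder--Narasimhan filtration of the Higgs bundle $(V,\varphi)$. The Higgs bundle $V/V_+$ has slopes $\le0$. A gap larger than $\deg\omega$ in the slopes of a bundle produces a $\varphi$-stable subbundle. Hence all subbundles of $V/V_+$ have slope at most $(n-1)\deg\omega<2gn$. Since $N_{j+1}-N_j\ge2gn$ for $j<n$, the object $V$ is admissible if and only if $V_+$ is.

In the presence of a form, $V_+$ is isotropic and $V_0=V_+^\perp/V_+$ is semistable. Let $\mathfrak l$ and $\mathfrak n$ be the Levi factor and the nilradical of the stabilizer of $V_+$. There are no nonzero Higgs morphisms from $V_+$ to $V_0$ or $V_+^*$. By Serre duality, $\mathbb H^2$ vanishes on the graded pieces of the complex $\mathfrak n\to\mathfrak n\otimes\omega$. So the objects with given $V_+$ and $V_0$ have total weight
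\[
q^{\chi(\mathfrak n\otimes\omega)-\chi(\mathfrak n)}=q^{\chi(\mathfrak l)-\chi(\mathfrak g)},
\]
and all of them are nilpotent.

Without a form, the same argument factors $\mathbf N^{GL}$ as the series of the admissible $V_+$ times a series involving only degrees $\le0$. So $\mathbf N^+$ is the series of the admissible $V_+$. Consequently $q^{-\chi(\mathfrak g_\nu)}[x^\nu]\,\mathbf N^G/\mathbf N^+$ counts the semistable nilpotent objects of class $\nu$.

Now take $\nu$ as in the theorem, so that $-2\chi(\mathfrak g_\nu)=\dim M$. By the choice of the $\theta_i$, no nonzero isotropic subbundle has degree $0$, and semistable objects are stable. For $SO_n$ with $n$ even, they fall into two families according to the conjugacy class at $p$, and reversing the orientation exchanges the two. This explains the constant $c$.

Over $\mathbb C$, the moduli space of stable Higgs bundles of class $\nu$ has finite quotient singularities and is homeomorphic to $M$ \cite{BGM}. Its Hitchin map is proper \cite{Si}, so scaling the Higgs field shows that it has the cohomology of the nilpotent cone, which is compact. Thus $H^j$ has weights both $\ge j$ and $\le j$. After spreading out and reducing modulo a large prime, the image under $\wt$ of the number of points of the nilpotent cone is therefore $\sum_j(-v)^j\dim H^j(M,\Q)$. This proves the theorem.
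\end{proof}

\end{document}
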